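\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CG}{\mathfrak{C}}
\newcommand{\DG}{\mathfrak{D}}
\newcommand{\FG}{\mathfrak{F}}
\newcommand{\AG}{\mathfrak{A}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\VG}{\mathfrak{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
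\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation}

\title{Quotients by finite linear groups of degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Noether's problem for finite subgroups $G$ of $\GL_5(\CC)$. We prove that $\CC^5/G$ is rational, except possibly when $G$ is primitive and its image in $\PGL_5(\CC)$ is $\PSL_2(\F_{11})$ or a group of order $75$. In the second case the quotient becomes rational after multiplication by a line. In particular, Noether's problem has a positive answer for the Horrocks--Mumford group and for every solvable group with a faithful representation of dimension at most five.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group acting linearly on a complex vector space $V$. This paper is about the question whether $V/G$ is rational. For the regular representation this is \textit{Noether's problem}. The answer is negative in general, already for $p$-groups (see \cite{Sa84}, \cite{Bo88}), so one would like to know up to which dimension it remains positive.

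For $\dim V\leqslant 3$ rationality follows from Castelnuovo's theorem. Dimension four was studied in \cite{KMP93}, \cite{Pr10}, \cite{HKY11} and \cite{Pr24}. These papers leave several groups for which even stable rationality is undecided (see \cite[Section 5]{BT17}). The earlier results in dimension five concern particular groups. They include the subgroups of $\SG_5$ permuting the coordinates (\cite{Ma89}, \cite{KW14}), the irreducible representations of $\SG_5$ (\cite{SB89}), and the group $\AG_6$, which was treated only recently (\cite{Sc26}, \cite{STZ26}). We prove the following theorem.

\begin{theorem}
\label{main}
Let $G\subset\GL_5(\CC)$ be a finite group and $\Gamma$ be its image in $\PGL_5(\CC)$. Then $\CC^5/G$ is rational, except possibly when $\Gamma$ is primitive and isomorphic to $\PSL_2(\F_{11})$ or to $\CG_5^2\rtimes\CG_3$. In the latter case $\CC^5/G\times\A^1$ is rational.
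\end{theorem}

The extra variable does not matter for the regular representation, so we get the following.

\begin{corollary}
\label{noether}
Let $G$ be a finite group with a faithful complex representation of dimension at most five. If $G$ modulo its centre is not $\PSL_2(\F_{11})$, then the field $\CC(x_g : g\in G)^G$ is purely transcendental over $\CC$. In particular, this holds if $G$ is solvable.
\end{corollary}

Each exception in Theorem \ref{main} is a single conjugacy class in $\PGL_5(\CC)$. We do not decide whether these two quotients are rational, and we prove nothing about $\PSL_2(\F_{11})$.

As a rule we divide by a normal subgroup first, and then look for an equivariant model of the quotient whose twisted forms are rational. For surfaces this method is developed in \cite{KaP10}, \cite{Tr14} and \cite{Tr18}. In dimension five it needs two new constructions. The first identifies the quotient of $\PP^4$ by the extended Heisenberg group with a component of a linear section of the spinor tenfold. The second is a family of icosahedral coverings of the line, built from curves of genus two, which sweeps out the five-dimensional representation of $\AG_5$ exactly once. We also use the Calogero--Moser matrix, which was brought into Noether's problem by Scavia, Tschinkel and Zhang \cite{STZ26}, and polynomial identities of the kind found by Mestre \cite{Me90}.

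The paper is organized as follows. Section 2 contains facts on quotients, conic bundles and linear groups. Section 3 deals with reducible groups, including those with an arbitrary four-dimensional summand. In Section 4 we study the normalizer of the Heisenberg group, and in Section 5 monomial groups. In Section 6 we go through the primitive groups and prove Theorem \ref{main} and Corollary \ref{noether}.

\begin{notation}
Varieties are defined over $\CC$ unless another field is named. We write $X\approx Y$ for birational equivalence. The symbols $\CG_n$, $\DG_{2n}$, $\AG_n$, $\SG_n$ stand for cyclic, dihedral, alternating and symmetric groups. We put $\VG_4=\CG_2^2$ and $\FG_{20}=\CG_5\rtimes\CG_4\subset\SG_5$.
\end{notation}

\section{Preliminaries}

\subsection{Quotients}

We begin with the no-name lemma (see e.g. \cite{CTS07}).

\begin{lemma}
\label{noname}
Let a finite group $\Gamma$ act faithfully on an irreducible variety $Y$, and let $\mathcal E$ be a $\Gamma$-linearized vector bundle of rank $r$ on $Y$. Then $\mathcal E/\Gamma\approx Y/\Gamma\times\A^r$ and $\PP(\mathcal E)/\Gamma\approx Y/\Gamma\times\PP^{r-1}$.
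\end{lemma}

For $r=1$ faithfulness is not needed, because the quotient of a line bundle by a group of scalars is again a line bundle. Hence for $V=V_1\oplus\ldots\oplus V_m$ one has
\begin{equation}
\label{cone}
V/G\approx\bigl(\PP(V_1)\times\ldots\times\PP(V_m)\bigr)/G\times\PP^m.
\end{equation}

If $\Gamma$ acts faithfully on $Y$ and acts on $X$, then the generic fibre of $(X\times Y)/\Gamma\to Y/\Gamma$ is a form of $X$ over $\CC(Y)^\Gamma$. We call it a \textit{twist} of $X$.

\begin{remark}
\label{brauer}
Let $\Gamma$ act faithfully on a projective variety $Y$. Let a central extension of $\Gamma$ with class $\beta\in H^2(\Gamma,\CC^*)$ act on a vector bundle $\mathcal E$ over $Y$, with $\CC^*$ acting by homotheties. The generic fibre of $\PP(\mathcal E)/\Gamma\to Y/\Gamma$ is a Severi--Brauer variety whose class is the image $\beta_Y$ of $\beta$ in the Brauer group of $\CC(Y)^\Gamma$. So the birational type of $\PP(\mathcal E)/\Gamma$ depends only on $\beta$ and on the rank of $\mathcal E$.

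Let $w$ be a divisorial valuation of $\CC(Y)$. The class $\beta_Y$ is unramified at the restriction of $w$ if the inertia group of $w$ is trivial. The same holds if the centre of $w$ is a point with cyclic stabilizer, since then $\beta$ vanishes on the decomposition group.
\end{remark}

\begin{theorem}[\cite{HKY11}]
\label{monomial3}
Let a finite group act on $(\CC^*)^3$ by compositions of group automorphisms and translations. Then the quotient is rational.
\end{theorem}

\subsection{Varieties over $\CC(t)$}

\begin{theorem}
\label{C1}
Let $k=\CC(t)$.

(i) On a geometrically rational variety over $k$ the $k$-points are dense \textup{(\cite{GHS03}, \cite[IV.6]{Ko96})}.

(ii) A smooth projective geometrically rational surface over $k$ with $K^2\geqslant5$ is $k$-rational \textup{(\cite{Isk96})}, and so is a torsor under a two-dimensional $k$-torus \textup{(\cite{Vo98})}.
\end{theorem}

\begin{corollary}
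\label{three}
Let $\alpha$ be a Brauer class of $\CC(\lambda,u)$ with $2\alpha=0$. Suppose that $\alpha$ ramifies at no more than three geometric points of the projective $u$-line over $\CC(\lambda)$. Then the function field of any Severi--Brauer variety of positive dimension with class $\alpha$ is purely transcendental over $\CC$.
\end{corollary}

\begin{proof}
By \cite{dJ04} the class $\alpha$ is the class of a conic, and the Severi--Brauer variety is birational to the product of this conic and a projective space. The conic extends to a conic bundle over $\PP^1_{\CC(\lambda)}$ that degenerates only at the ramification points. This surface has $K^2\geqslant 8-3$, so Theorem \ref{C1}(ii) applies.
\end{proof}

\subsection{Groups}

\begin{theorem}[{\cite{Bl17}, see also \cite{CS19}}]
\label{class4}
Up to conjugation a finite primitive subgroup of $\PGL_4(\CC)$ is one of the following:

(i) a group containing the Heisenberg group $\CG_2^4$ as a normal subgroup, with quotient contained in $\mathrm{Sp}_4(\F_2)\cong\SG_6$;

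(ii) $\AG_5\times B$, where $B$ is $\AG_4$, $\SG_4$ or $\AG_5$, or $\AG_5\wr\CG_2$, acting on $\PGL_2\subset\PP^3$ by left and right translations and inversion;

(iii) $\AG_5$ or $\SG_5$ (two classes each, of which exactly one lifts to $\GL_4$), $\AG_6$, $\SG_6$, $\AG_7$, $\PSL_2(\F_7)$ or $\PSp_4(\F_3)$.
\end{theorem}

Let $\zeta$ be a primitive fifth root of unity. The \textit{Heisenberg group} $\CG_5^2\subset\PGL_5(\CC)$ is generated by $x_j\mapsto x_{j+1}$ and $x_j\mapsto\zeta^jx_j$, where $j\in\F_5$. Its normalizer is $\CG_5^2\rtimes\SL_2(\F_5)$, the projective Horrocks--Mumford group.

\begin{theorem}[{\cite{Br67}, see also \cite[Section 5]{CMS26}}]
\label{class5}
Up to conjugation a finite primitive subgroup of $\PGL_5(\CC)$ is $\SG_5$, $\AG_6$, $\SG_6$, $\PSp_4(\F_3)$, $\PSL_2(\F_{11})$, or $\CG_5^2\rtimes K$, where $K\subset\SL_2(\F_5)$ is irreducible on $\F_5^2$.
\end{theorem}

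\subsection{Calogero--Moser matrices}

For $x\in\CC^n$ with distinct coordinates put $X=\operatorname{diag}(x_1,\ldots,x_n)$, and let $M$ be the skew-symmetric matrix with $M_{ij}=(x_i-x_j)^{-1}$. Its eigenvalues are $\pm\lambda_1,\ldots,\pm\lambda_r$, where $r=\lfloor n/2\rfloor$, and also $0$ if $n$ is odd. The next lemma combines the classical duality of Calogero--Moser pairs (see \cite{Wi98}) with a variant of the Pfaffian argument of \cite{STZ26}.

\begin{lemma}
\label{CM}
If $x$ is real, then the eigenvalues of $M$ are distinct. If they are distinct, then in a suitable eigenbasis of $M$ one has $X_{\lambda\mu}=(\mu-\lambda)^{-1}$ for eigenvalues $\lambda\ne\mu$, and the diagonal entries $p(\lambda)$ of $X$ satisfy $p(-\lambda)=p(\lambda)$. There is an alternating rational function $\delta(x)$ with $\delta^2=\lambda_1^2\cdots\lambda_r^2$. The pairs $(\lambda,p(\lambda))$ and the number $\delta(x)$ determine the $\AG_n$-orbit of $x$.
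\end{lemma}

\begin{proof}
One has $[X,M]+I=ee^T$, where $e=(1,\ldots,1)^T$. For real $x$ the matrix $M$ is diagonalizable. The diagonal block of $[X,M]+I$ on an eigenspace of $M$ is the identity, so the eigenspaces are lines.

In an eigenbasis $[X,M]+I$ has rank one and unit diagonal. After rescaling the basis all its entries equal $1$, which gives $X_{\lambda\mu}$. Transposition fixes $X$ and exchanges the spectral projectors for $\lambda$ and $-\lambda$, so $p$ is even. Thus the pairs determine $X$ up to conjugation.

For even $n$ take for $\delta$ a constant multiple of the Pfaffian of $M$. For odd $n$ take a constant multiple of the Pfaffian of $M$ bordered by $e$. The square of this Pfaffian is $e^T\operatorname{adj}(M)e$, which equals $\tr\operatorname{adj}(M)$ because $\tr(\operatorname{adj}(M)[X,M])=0$.
\end{proof}

\section{Reducible groups}

The aim of this section is the following statement.

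\begin{proposition}
\label{reducible}
If a finite group $G\subset\GL_5(\CC)$ is reducible, then $\CC^5/G$ is rational.
\end{proposition}

By \eqref{cone} we have to study quotients of $\PP^2\times\PP^1$ and of $\PP^3$, and we may use two extra variables. In the first two lemmas a group acting on a product is analysed through the kernels of its actions on the factors, as in \cite[Section 3]{Tr18}.

\begin{lemma}
\label{P2P1}
Let $G\subset\PGL_3(\CC)\times\PGL_2(\CC)$ be a finite group whose image $G_1$ in $\PGL_3(\CC)$ is irreducible. Then $(\PP^2\times\PP^1)/G$ is rational.
\end{lemma}

\begin{proof}
Let $N_1$ and $N_2$ be the intersections of $G$ with the factors. The group $D=G/(N_1\times N_2)\cong G_1/N_1$ acts faithfully on $S=\PP^2/N_1$ and on $\PP^1/N_2\cong\PP^1$, and our quotient is $(S\times\PP^1)/D$. If $D$ does not contain $\VG_4$, then it lifts to $\GL_2$. In this case the quotient is birational to $S/D\times\PP^1$, which is rational by Castelnuovo's theorem.

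Suppose that $D\supset\VG_4$. It suffices to show that the twist of $S$ over $\CC(\PP^1)^D$ is rational. We check that Theorem \ref{C1}(ii) applies.

If $G_1$ is primitive, then it is simple or has the form $\CG_3^2\rtimes K$, where $K$ is $\CG_4$, the quaternion group or $\SL_2(\F_3)$ (see \cite{Bl17}). In the first case $S=\PP^2$. In the second case the conditions $\VG_4\subset D\subset\PGL_2$ force $N_1=\CG_3^2\rtimes\CG_2$. This is the image of a reflection group with degrees $3,3,6$. So $S=\PP(1,1,2)$, and its minimal resolution has $K^2=8$.

Let $G_1$ be monomial with diagonal subgroup $A$. If $N_1\not\subset A$, then $N_1$ contains an element $\sigma$ permuting the coordinates cyclically. It also contains $[\sigma,A]$, which has index $1$ or $3$ in $A$. Then $|D|$ divides $6$, a contradiction. So $N_1\subset A$, and the twist of $S$ is birational to a torsor under a torus.
\end{proof}

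\begin{lemma}
\label{imprimitive4}
If a finite group $\Gamma\subset\PGL_4(\CC)$ is irreducible and imprimitive, then $\PP^3/\Gamma$ is rational.
\end{lemma}

For non-solvable $\Gamma$ this is \cite[Theorem 5.4.2]{Pr24}. According to that paper a more general result is only announced in \cite{Pr10}, so we give a proof for solvable groups.

\begin{proof}
By Theorem \ref{monomial3} we may assume that $\Gamma$ is solvable and not monomial. Then $\Gamma$ exchanges two skew lines, and the stabilizer of each line acts on it as a group $A$ isomorphic to $\AG_4$ or $\SG_4$. The blowup of these lines is a $\PP^1$-bundle over $Q=\PP^1\times\PP^1$. The kernel of the action on $Q$ is a cyclic group $\CG_n$. The quotient by it is $\PP(\OO(-n,0)\oplus\OO(0,-n))$, with an action of $\Delta=\Gamma/\CG_n$ as in Remark \ref{brauer}. Let $\beta$ be the corresponding class, and let $\Delta_0\subset A\times A$ be the subgroup of $\Delta$ preserving the rulings. Then $\beta|_{\Delta_0}=n\alpha_1=n\alpha_2$, where $\alpha_i$ is the class of the action on the $i$-th factor.

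If $\Delta_0$ is not faithful on the factors, then it contains $\VG_4\times\VG_4$. On $\VG_4\times1$ one has $\alpha_1\ne0$ and $\alpha_2=0$, so $n$ is even and $\beta|_{\Delta_0}=0$. Hence $\beta$ is the class of an action on $\PP^1$ induced from a character, and $\PP^3/\Gamma\approx(Q\times\PP^1)/\Delta$. The group $\VG_4\times\VG_4\subset[\Delta_0,\Delta_0]$ acts trivially on this $\PP^1$. After dividing by it we get $(\PP^1)^3$, and $\Delta_0$ acts on each of the first two factors as $\CG_3$ or $\SG_3$. So $\Delta$ preserves an open torus and Theorem \ref{monomial3} applies.

Otherwise $\Delta_0$ is conjugate to the diagonal, and $\Delta$ lies in its normalizer $\SG_4\times\CG_2$, where $\CG_2$ exchanges the factors. The case $\beta=0$ follows from Lemma \ref{noname}. If $\Delta$ is isomorphic to $\AG_4\times\CG_2$ or $\SG_4$, then the only nonzero class comes from the projection $\Delta\to\SG_4\subset\PGL_2$. The generic fibre of $(Q\times\PP^1)/\Delta\to\PP^1/\Delta$ is a twist of $Q/\CG_2=\PP^2$ or of $Q$, and we use Theorem \ref{C1}(ii).

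Finally, $\Delta=\SG_4\times\CG_2$ acts on the affine quadric $x^2+y^2+z^2=1$ by signed permutations. Its invariants are generated by the second and third elementary symmetric functions $\lambda$ and $u$ of $x^2,y^2,z^2$. At finite points of the $u$-line the inertia is nontrivial only for $u=0$ and for the two roots of the discriminant. Valuations over $u=\infty$ are centred at the eight points at infinity where $x^2,y^2,z^2$ are proportional to the three cube roots of unity. These points have stabilizer $\CG_6$. So Remark \ref{brauer} and Corollary \ref{three} apply.
\end{proof}

Consider the Segre cubic and the Igusa quartic in the hyperplane $\sum x_i=0$ of $\PP^5$:
$$
Z_3=\Bigl\{\sum x_i^3=0\Bigr\},\qquad Z_4=\Bigl\{4\sum x_i^4=\Bigl(\sum x_i^2\Bigr)^2\Bigr\}.
$$
They are projectively dual, hence $\SG_6$-equivariantly birational, and $Z_4\cong\PP^3/\CG_2^4$ (see \cite{KMP93}, \cite{Dol12}). Real points are Zariski dense in both, so Lemma \ref{CM} applies at their general points.

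\begin{lemma}
\label{SegreA5}
The quotient of $Z_3$ by the group $\AG_5$ fixing $x_6$ is rational.
\end{lemma}

\begin{proof}
We use Lemma \ref{CM} for $n=5$ and choose signs so that $\lambda_1\lambda_2=\delta$. Put $p=(p(0),p(\lambda_1),p(\lambda_2))$. The equation $\tr X^3=(\tr X)^3$ of $Z_3$ becomes
$$
\sum_\lambda p(\lambda)^3-\Bigl(\sum_\lambda p(\lambda)\Bigr)^3=3\sum_{\lambda\ne\mu}\frac{p(\lambda)}{(\lambda-\mu)^2}.
$$
The two sides have no common factor, so they are nonzero at a general point. Thus $(\lambda_1,\lambda_2)$ and $[p]\in\PP^2$ determine $p$ up to sign. This change of sign corresponds to $x\mapsto-x$. Therefore $x\mapsto((\lambda_1:\lambda_2),[p])$ gives a birational map from $Z_3/\AG_5$ to $(\PP^1\times\PP^2)/\SG_2$. The latter is rational by Lemma \ref{noname}.
\end{proof}

\begin{lemma}
\label{IgusaA6}
The quotient $Z_4/\AG_6$ is rational.
\end{lemma}

\begin{proof}
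We use Lemma \ref{CM} for $n=6$. Put $\nu_i=(2\lambda_i)^{-2}$ and $p_i=p(\lambda_i)$, so that $p_1+p_2+p_3=0$. Expanding the traces gives $4\tr X^4-(\tr X^2)^2=4(q+c)$, where
$$
q=2\sum\nu_i\cdot\sum p_i^2-12\sum\nu_ip_i^2,
$$
$$
c=\sum\nu_i^2-34\sum_{i<j}\nu_i\nu_j+32\sum_{i<j}\frac{\nu_i\nu_j(\nu_i+\nu_j)(2\nu_i+2\nu_j-\nu_k)}{(\nu_i-\nu_j)^2},
$$
and $k$ is the third index. The functions $p_i$, $\nu_i$ and $(8\delta)^{-1}=\sqrt{\nu_1\nu_2\nu_3}$ have degrees $1$, $2$ and $3$ in $x$. Write
$$
\nu_i=m(1+v_i),\qquad p_i=\frac{1}{8\delta m}\Bigl(yv_i+z\bigl(v_i^2+\tfrac23a\bigr)\Bigr),
$$
where $v_1,v_2,v_3$ are the roots of $v^3+av+au$. Then $a,u,y,z$ generate the function field of $Z_4/\AG_6$. Put
$$
b=1+a-au,\qquad h=4a+3,\qquad d=4a+27u^2,
$$
$$
g=16a^2-(180u^2-672u+276)a+2025u^2-1440u+192.
$$
Then $\nu_1\nu_2\nu_3=m^3b$ and $c=-9m^2g/d$. The equation $q+c=0$ becomes
$$
4ab\bigl(3(1+3u)y^2+(9u-4a)yz-a(1+3u)z^2\bigr)=9g/d.
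$$
The binary form in brackets has discriminant $hd$. So this is a conic over $\CC(a,u)$ with the quaternion class
$$
\alpha=\bigl(hd,\ ab(1+3u)gd\bigr).
$$
On the curves $a=0$, $b=0$ and $1+3u=0$ the function $hd$ is the square of $9u$, of $(3u+1)(3u-2)/(u-1)$ and of $4a+3$ respectively. Hence $\alpha$ is unramified along them.

The curves $h=0$, $d=0$ and $g=0$ all pass through the point $(u,a)=(\frac13,-\frac34)$, and the last one is singular at $(\frac{11}{15},-\frac{15}{4})$. Define $\kappa$ by
$$
a=-\tfrac34+(3u-1)\bigl(\kappa(15u-11)-\tfrac52\bigr).
$$
Then $\CC(a,u)=\CC(\kappa,u)$, and
$$
h=(3u-1)h_1,\qquad d=(3u-1)d_1,\qquad g=(3u-1)(15u-11)^2g_1,
$$
where $h_1,d_1,g_1$ have degree one in $u$. Thus $\alpha=(h_1d_1,\,ab(1+3u)g_1d_1)$. Both entries have even degree in $u$, so $\alpha$ ramifies only at the zeros of $h_1d_1g_1$. It remains to apply Corollary \ref{three}.
\end{proof}

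\begin{lemma}
\label{spin}
The quotients of $\PP^3$ by $\AG_6$ and $\SG_6$ are rational, and so is $\PP^3/\AG_7\times\PP^2$.
\end{lemma}

\begin{proof}
For $n=6,7$ let $L_n$ be the variety of lines on the quadric $\sum x_i=\sum x_i^2=0$ in $\PP^{n-1}$. One has $L_6\cong\PP^3$, and $L_7$ is the projectivized cotangent bundle of the space $\PP^3$ of planes of one family. This gives the actions of $\AG_6$, $\SG_6$ and $\AG_7$ from Theorem \ref{class4}. By Lemma \ref{noname} one has $L_7/\AG_7\approx\PP^3/\AG_7\times\PP^2$.

Choosing a basis on a line we get $L_n\approx\widetilde L/\PGL_2$. Here $\widetilde L$ consists of the $n$-tuples of pairwise independent vectors $v_i\in\CC^2$, up to a common factor, with $\sum v_i=0$ and $\sum v_i\otimes v_i=0$. Its dimension is $2n-6$.

Write $v_i=a_i(1,z_i)$ and $P=\prod(z-z_i)$. By Lagrange interpolation the two conditions mean that
$$
a_i=C(z_i)/P'(z_i),\qquad a_i^2=R(z_i)/P'(z_i)
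$$
for unique polynomials $C$ and $R$ with $\deg C\leqslant n-3$ and $\deg R\leqslant n-4$. So
$$
C^2=RP'-LP=:\DD P,\qquad \deg L\leqslant n-5.
$$
The operators $\DD$ of this shape that take binary forms of degree $n$ to forms of degree $2n-6$ make up a space $\PP^{2n-9}$. In this way $\widetilde L/\SG_n$ is $\PGL_2$-equivariantly identified with an open set of triples $([\DD],[C],[P])$ such that $[\DD P]=[C^2]$.

A non-injective $\DD$ is determined by $R$ up to finitely many choices, since $L/R$ is then the logarithmic derivative of a polynomial of degree at most $n$. For such $\DD$ the form $C$ lies in a proper subvariety and $P$ moves in a pencil. These triples have dimension at most $2(n-4)+1<2n-6$, and we discard them.

For injective $\DD$ the form $P$ is determined by $C$. The point $[C]$ runs over a threefold $F_\DD$, which is $\PP^3$ for $n=6$ and a quadric in $\PP^4$ for $n=7$. The general quadric is smooth, because for $\DD P=(z(1-z)P)'$ its equation is $\int_0^1C^2dz=0$. Comparing dimensions, we see that $\widetilde L/\SG_n$ is birational to the total space of the family $F_\DD$.

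Fix a general $\DD$, and let $q_j$ be the roots of $R$. The equalities
$$
C(z_i)^2=R(z_i)P'(z_i),\qquad C(q_j)^2=-L(q_j)P(q_j)
$$
show that $\prod P'(z_i)$ equals $\prod L(q_j)$ up to squares and constants. So the discriminant of $P$ is a square on $F_\DD$. Hence the double covering $L_n/\AG_n\to L_n/\SG_n$ is induced from a double covering of the rational quotient $\PP^{2n-9}/\PGL_2$.

For $n=7$ a general $\DD$ has trivial stabilizer in $\PGL_2$, since the residues of $L/R$ at the three roots of $R$ are distinct. So $L_7/\AG_7$ is fibred in smooth three-dimensional quadrics over a unirational surface. This surface is rational, and the fibration has a rational section by the Tsen--Lang theorem.

For $n=6$ we normalize $R=z$, which reduces $\PGL_2$ to the normalizer of $\CC^*$. So $L_6/\SG_6$ and $L_6/\AG_6$ are fibred over rational curves with general fibre $\PP^3/\CC^*$. The generic fibre is birational to a torsor under a two-dimensional torus, and Theorem \ref{C1}(ii) applies.
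\end{proof}

\begin{lemma}
\label{other4}
If $\Gamma$ is of type (ii) or (iii) in Theorem \ref{class4}, then $\PP^3/\Gamma\times\PP^2$ is rational.
\end{lemma}

\begin{proof}
The groups $\AG_5\wr\CG_2$, $\PSp_4(\F_3)$ and the liftable $\SG_5$ are images of reflection groups, so their quotients are weighted projective spaces. The groups $\AG_6$, $\SG_6$ and $\AG_7$ are covered by Lemma \ref{spin}.

Let $\Gamma=\AG_5\times B$. By \cite{MU83} the variety $\PGL_2/B$ is the open orbit in a smooth Fano threefold $Y$, which is a quadric, a quintic del Pezzo threefold or a threefold of genus $12$. By Lemma \ref{noname} one has $\PP^3/\Gamma\times\PP^2\approx(Y\times\PP^2)/\AG_5$. Every quaternion algebra is a symbol, so every $\PGL_2$-torsor reduces to $\VG_4\subset B$. Hence the twist of $Y$ over the rational field $\CC(\PP^2)^{\AG_5}$ has a point. A form of any of these three threefolds that has a point is rational by \cite[Theorem 1.1]{KuP23}.

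For $\Gamma=\AG_5$ or $\PSL_2(\F_7)$ one has $\PP^3/\Gamma\times\PP^2\approx(\PP^3\times\PP^2)/\Gamma$. This is a Severi--Brauer variety over $\PP^2/\Gamma$ whose class has order at most two. For $\AG_5$ it is trivial or birational to $(\PP^2\times\PP^1)/\AG_5\times\PP^2$, and we use Lemma \ref{P2P1}.

For $\PSL_2(\F_7)$ let $f_4,f_6,f_{14}$ be Klein's invariants. Then $\CC(\PP^2)^\Gamma=\CC(\lambda,u)$, where $\lambda=f_4^3/f_6^2$ and $u=f_{14}/(f_4^2f_6)$. The branch curve has weighted degree $42$, so it gives at most three finite points of the $u$-line. Valuations over $u=\infty$ are centred at the points $f_4=f_6=0$, whose stabilizer is $\CG_7$. So Corollary \ref{three} applies.

Finally, let $\Gamma=\SG_5$ be non-liftable, and let $\Sigma$ be the quintic del Pezzo surface. All forms of $\Sigma$ are rational (see \cite{SD72}), so $\PP^3/\Gamma\times\PP^2\approx(\PP^3\times\Sigma)/\Gamma$. Since $H^2(\SG_5,\CC^*)=\Z/2$, Remark \ref{brauer} shows that this variety is the same for all non-liftable actions on $\PP^3$. One of them is induced from $\AG_5\subset\PGL_2$, and it is covered by Lemma \ref{imprimitive4}.
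\end{proof}

\begin{proof}[Proof of Proposition \ref{reducible}]
We apply \eqref{cone} to the decomposition into irreducible summands. If there are at least three summands, then Castelnuovo's theorem suffices. For summands of dimensions $3$ and $2$ we use Lemma \ref{P2P1}.

It remains to prove that $\PP^3/\Gamma\times\PP^2$ is rational for every finite $\Gamma\subset\PGL_4(\CC)$. We use induction on $|\Gamma|$. A reducible $\Gamma$ corresponds to at least three summands. So by Lemmas \ref{imprimitive4} and \ref{other4} we may assume that $\Gamma$ is of type (i). Then $\PP^3/\Gamma\approx Z_3/H$, where $H=\Gamma/\CG_2^4\subset\SG_6$.

Since $\Gamma$ is primitive, $H$ preserves no nonzero isotropic subspace of $\F_2^4$. That is, $H$ lies in no subgroup of order $48$. By the lists of maximal subgroups of $\SG_6$ and $\SG_5$ one of the following holds.
\begin{itemize}
\item $H$ is $\SG_6$ or the stabilizer $\SG_5$ of a coordinate. Then $Z_3/H$ is $\PP(2,4,5,6)$ or $\PP(1,2,4,5)$.
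\item $H$ is $\AG_6$ or the subgroup $\AG_5$ fixing a coordinate. Then we use Lemma \ref{IgusaA6} or \ref{SegreA5}.
\item $H\subset\SG_3\wr\CG_2$. Then $H$ fixes a node of $Z_3$, and we project from it.
\item $H$ lies in a transitive subgroup $\SG_5$. The cubic $Z_3$ is the moduli space of six points on $\PP^1$, which $\SG_6$ permutes through an outer automorphism (see \cite[Chapter 9]{Dol12}). So $H$ fixes one of the six points, and we send that point to infinity.
\end{itemize}
In the last two cases $Z_3$ is $H$-equivariantly birational to $\PP^3$ with a regular action of $H$, and the induction hypothesis applies.
\end{proof}

\section{The normalizer of the Heisenberg group}

The central involution $\iota\in\SL_2(\F_5)$ acts on $\PP^4$ by $x_j\mapsto x_{-j}$. This section is devoted to the following statement.

\begin{proposition}
\label{heisenberg}
Let $\Gamma=\CG_5^2\rtimes K$, where $\iota\in K\subset\SL_2(\F_5)$. Then $\PP^4/\Gamma\times\PP^1$ is rational.
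\end{proposition}

The group $\AG_5=\SL_2(\F_5)/\langle\iota\rangle$ acts on $Y=\PP^4/(\CG_5^2\rtimes\langle\iota\rangle)$. We are going to show that the twists of $Y$ over $\CC(t)$ are rational. We need some properties of the Horrocks--Mumford bundle $\mathcal F$, which has rank two and $c_1=5$.

\begin{theorem}[{\cite{HM73}, \cite{BHM87}}]
\label{HM}
(i) The space $H^0(\mathcal F)$ has dimension four, and $\CG_5^2\rtimes\SL_2(\F_5)$ acts on its projectivization irreducibly through $\AG_5$.

(ii) The quintics $s\wedge s'$, where $s,s'\in H^0(\mathcal F)$, generate the ideal sheaf of $25$ disjoint lines. These are the translates of the line in the fixed locus of $\iota$. A general section vanishes on an abelian surface of degree $10$ that meets each of the lines in six points.

(iii) The sections vanishing on a double structure on an elliptic quintic scroll sweep out a smooth rational sextic $C_6\subset\PP(H^0(\mathcal F))$.
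\end{theorem}

Restriction to $C_6$ identifies $W=H^0(\mathcal F)^*$ with the unique four-dimensional space of binary sextics invariant under the icosahedral group. This space is spanned by the partial derivatives of Klein's septics $z^7-7z^2w^5$ and $7z^5w^2+w^7$ (see \cite{Kl84}). So it has the basis
$$
f_1=z^2w^4,\quad f_2=z^4w^2,\quad f_3=z^6-2zw^5,\quad f_4=2z^5w+w^6.
$$

\begin{lemma}
\label{resultant}
The variety $Y$ is $\AG_5$-equivariantly birational to the double covering of $\Gr(2,W)$ given by the square root of the resultant.
\end{lemma}

\begin{proof}
Let $\Theta$ send a point of $\PP^4$ to the pencil of sections vanishing there. By Theorem \ref{HM}(ii) it is a morphism from the blowup of the $25$ lines to the quadric $\Gr(2,H^0(\mathcal F))=\Gr(2,W)$. The hyperplane class pulls back to $h=5H-E$, where $H$ is a hyperplane and $E$ is the exceptional divisor. One has $h^4=625-25\cdot17=200$. So $\Theta$ has degree $100$ and induces a map of degree two on $Y$.

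The ramification divisor of $\Theta$ has class $-5H+2E+4h=3h+E$. Each component of $E$ is fixed pointwise by a conjugate of $\iota$, so the quotient map already ramifies along $E$. If the double covering is branched in a hypersurface of degree $b$, it follows that $50\cdot2b\leqslant3h^4$. Thus $b\leqslant6$.

The pencils meeting $C_6$ form a hypersurface of degree six, whose equation is the resultant. We check that it lies in the branch locus. Let $s\in C_6$ be general, let $S$ be its scroll, and let $X$ be the zero locus of a general section $s'$.

Suppose that $S\cap X$ is contained in the $25$ lines. Then it is finite of length $50$. The section $s'$ does not vanish at a prescribed point of a line, since a common zero of all sections would have at least $12$ translates on that line. So $S$ contains one of the lines, and hence all of them. This gives $150$ points of $S\cap X$, a contradiction.

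Therefore the union of the scrolls dominates the hypersurface of pencils meeting $C_6$. The fibres of $\Theta$ are not reduced along this union, because $s$ vanishes on a double structure. So the branch divisor is given by the resultant. The identification is equivariant, since the action of a perfect group has at most one lift to a double covering.
\end{proof}

Let $\Xi$ be the dual of the space of binary quintics, with coordinates $\xi_i=\xi(z^iw^{5-i})$. The \textit{Bezoutian} $\operatorname{Bez}(f,g)$ of two sextics is the quadratic form on $\Xi$ obtained from
$$
\bigl(f(z,1)g(z',1)-f(z',1)g(z,1)\bigr)/(z-z')
$$
by replacing $z^iz'^j$ with $\xi_i\xi_j$. It is $\SL_2$-equivariant, and its determinant is the resultant up to sign.

\begin{lemma}
\label{bezout}
There are two-dimensional representations $A$ and $B$ of $\SL_2(\F_5)$ and equivariant linear maps $M\colon\Xi\to\Hom(W,A)$ and $N\colon\Xi\to\Hom(B,W)$ such that
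$$
\tfrac52\operatorname{Bez}(f,g)(\xi)=\det\bigl(M(\xi)f,M(\xi)g\bigr)+\det\bigl(f,g,N_1(\xi),N_2(\xi)\bigr)
$$
for all $f,g\in W$. Here $N_1$ and $N_2$ are the columns of $N$.
\end{lemma}

\begin{proof}
The map $M(\xi)f=\frac12(\xi(\partial_zf),\xi(\partial_wf))$ is equivariant. Put $\eta=\xi_5-2\xi_0$ and $\theta=2\xi_5+\xi_0$. In the basis $f_i$ we have the matrix of $M$, and we define $N$, as follows:
$$
M=\begin{pmatrix}\xi_1&2\xi_3&\theta+\eta&5\xi_4\\2\xi_2&\xi_4&-5\xi_1&\theta-\eta\end{pmatrix},\qquad
N^T=\begin{pmatrix}5\xi_2&\eta&\xi_3&-\xi_4\\-\theta&5\xi_3&-\xi_1&-\xi_2\end{pmatrix}.
$$
The identity follows by comparing the minors of these matrices with the forms $b_{ij}=\frac12\operatorname{Bez}(f_i,f_j)$:
\begin{gather*}
b_{21}=\xi_2\xi_3,\qquad b_{31}=\xi_1^2+\xi_2\xi_5+\xi_3\xi_4,\qquad b_{41}=\xi_3^2+2\xi_2\xi_4-\xi_0\xi_1,\\
b_{32}=\xi_2^2+2\xi_1\xi_3+\xi_4\xi_5,\qquad b_{42}=\xi_4^2-\xi_0\xi_3-\xi_1\xi_2,\\
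b_{34}=\xi_5^2+\xi_0\xi_5-\xi_0^2+5\xi_1\xi_4+5\xi_2\xi_3.
\end{gather*}
By the identity $N_1\wedge N_2$ is equivariant. Any other pair of linear maps with the same exterior product differs from $(N_1,N_2)$ by a unimodular matrix of rational functions of degree zero. These functions are regular outside the set $N_1\wedge N_2=0$, which has codimension at least two. So they are constant. This defines the action on $B$.
\end{proof}

\begin{lemma}
\label{spinor}
Every twist of $Y$ over $k=\CC(t)$ by a subgroup of $\AG_5$ is $k$-rational.
\end{lemma}

The last step of the proof is the classical tangential projection of a linear section of the spinor tenfold (cf. \cite{CMR04}). We give the details since our section need not be smooth.

\begin{proof}
For a plane $l\subset W$ consider the eight-dimensional space
$$
E_l=\Hom(l,A)\oplus\Hom(B,W/l)
$$
with the split quadratic form $\det+\det$. By Lemma \ref{bezout} this form pulls back to a multiple of the Bezoutian of $l$ under the map $\Xi\to E_l$ given by $M$ and $N$. So for general $l$ the image of $\Xi$ is a nondegenerate subspace of dimension six. Its annihilator $\Pi_l\subset E_l^*$ is a nondegenerate plane whose discriminant is the resultant up to squares. By Lemma \ref{resultant} we may regard a general point of $Y$ as a plane $l$ with one of the two isotropic lines in $\Pi_l$.

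All the spaces $E_l^*$ lie in $\Hom(A,W)\oplus\Hom(W,B)$. In the corresponding $\PP^{15}$ consider the variety $S$ of pairs $(\varphi,\psi)$ with
$$
\psi\varphi=0,\qquad \Lambda^2\varphi+\Lambda^2\psi=0,
$$
where $\Lambda^2W^*$ is identified with $\Lambda^2W$. These are the equations of the spinor tenfold, written with respect to $\mathrm{Spin}_6\times\mathrm{Spin}_4$. The intersection $Q_l=S\cap\PP(E_l^*)$ is the six-dimensional quadric of isotropic lines. Let $\Pi\subset\PP^{15}$ be the linear subspace annihilating the image of $\Xi$. Then $\Pi\cap\PP(E_l^*)=\PP(\Pi_l)$, and we get an $\AG_5$-equivariant map $Y\dashrightarrow S\cap\Pi$.

This map is birational onto its image, because $l$ is the image of $\varphi$. Indeed, it is enough to see that $\varphi$ has rank two for one plane with nonzero resultant. For $l=\langle f_3,f_4\rangle$ the plane $\Pi_l$ consists of the pairs
$$
\varphi=(\alpha f_3,\beta f_4),\qquad \psi=\bigl((\beta-\alpha)f_2^*,(\alpha+\beta)f_1^*\bigr).
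$$
Its nonzero isotropic vectors satisfy $\alpha\beta=\pm(\alpha^2-\beta^2)$, so $\alpha\beta\ne0$. We now identify $Y$ with its image.

Let $y\in Y$ be a general point, and let $\pi\colon S\dashrightarrow\PP^4$ be the projection from the embedded tangent space $T_yS$. In the standard chart centred at $y$ the variety $S$ consists of the points $(1:\omega:\omega\wedge\omega)$ with $\omega\in\Lambda^2\CC^5$, and $\pi$ is given by the last group of coordinates. Hence each fibre of $\pi$ on $S\setminus T_yS$ is an affine space $\Lambda^2\CC^4$, on which hyperplanes through $y$ are given by affine linear equations. So the nonempty fibres of $\pi$ on $(S\cap\Pi)\setminus T_yS$ are affine spaces.

Let $y'$ be the second point of $Y$ over the same plane $l$. The line $yy'=\PP(\Pi_l)$ is not contained in $S$, and $S$ is cut out by quadrics, so $y'\notin T_yS$. The space $T_yS$ contains the hyperplane $T_yQ_l$ of $\PP(E_l^*)$. Therefore $\pi$ contracts $Q_l$, and $Q_l$ is the closure of the fibre through $y'$. But $Q_l\cap\Pi=\{y,y'\}$. By semicontinuity the fibres of $\pi$ on $S\cap\Pi$ are zero-dimensional near $y'$, so they are single points. Thus $\pi\colon Y\dashrightarrow\PP^4$ is birational.

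On a twist of $Y$ we can choose $y$ to be a $k$-point by Theorem \ref{C1}(i). The twist of $\PP^{15}$ is then a projective space, and $\pi$ is defined over $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heisenberg}]
Let $\Gamma$ act on $\CC^2$ through $K\subset\SL_2(\F_5)\subset\SL_2(\CC)$. By Lemma \ref{noname} one has
$$
\PP^4/\Gamma\times\PP^1\approx(\PP^4\times\PP^1)/\Gamma=(Y\times\PP^1)/\overline K,\qquad \overline K=K/\langle\iota\rangle.
$$
The group $\overline K$ acts faithfully on $\PP^1$. So the generic fibre over $\PP^1/\overline K$ is a twist of $Y$, which is rational by Lemma \ref{spinor}.
\end{proof}

\section{Monomial groups}

An irreducible imprimitive group of degree five is monomial. Here we prove the following.

\begin{proposition}
\label{monomial}
If a finite group $\Gamma\subset\PGL_5(\CC)$ is irreducible and monomial, then $\PP^4/\Gamma\times\PP^1$ is rational.
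\end{proposition}

Let $A$ be the diagonal subgroup of $\Gamma$. The group $H=\Gamma/A$ is a transitive subgroup of $\SG_5$. Denote its permutation representation by $V_1$. Let $V_\chi$ be the representation of $\AG_5$ induced from a nontrivial character $\chi$ of $\AG_4$; this is the irreducible representation of dimension five. In both cases the product $t=x_0x_1x_2x_3x_4$ of the coordinates is invariant.

\begin{lemma}
\label{lattices}
The $H$-variety $\PP^4/A$ is equivariantly birational to one of the following:

(i) $\PP(V_1)$;

(ii) $\PP(V_\chi)$, where $H=\AG_5$;

(iii) $\{t=1\}\subset V_1$, where $H\ne\CG_5$;

(iv) $\{t=1\}\subset V_\chi$, where $H=\AG_5$;

(v) $\PP^4/A_d$, where $H=\FG_{20}$ permutes the coordinates, $d$ is $1$ or $2$, and $A_d$ consists of the maps $x_j\mapsto\zeta^{f(j)}x_j$ with $\deg f\leqslant d$.
\end{lemma}

\begin{proof}
Identify $\Z^5/\Z(1,\ldots,1)$ with $\Z[\zeta]$, and put $\Lambda_i=(1-\zeta)^i\Z[\zeta]$. The torus $T\subset\PP^4$ has character lattice $\Lambda_1$. So the character lattice $\Lambda$ of $T/A$ is an $H$-stable ideal.

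The ring $\Z[\zeta]$ and its real subring are principal ideal domains, and only $5$ ramifies. Hence $\Lambda\cong\Lambda_1$ for $H=\CG_5$. For $\DG_{10}$ one has $\Lambda\cong\Lambda_0$ or $\Lambda_1$, and for $\FG_{20}$ one has $\Lambda\cong\Lambda_i$ with $0\leqslant i\leqslant3$. The $\AG_5$-modules $\Lambda_1/p\Lambda_1$ for $p\ne5$ and $\Lambda_1/\Lambda_4$ are irreducible. So $\Lambda\cong\Lambda_0$ or $\Lambda_1$ if $H\supset\AG_5$.

The $H$-variety $T/A$ is determined by $\Lambda$ and by a class in
$$
H^1(H,\Hom(\Lambda,\CC^*))=H^2(H,\Lambda^\vee).
$$
The $5$-part of this group vanishes, since $\Lambda^\vee$ has no $\CG_5$-invariants. For $p\ne5$ the module $(\Lambda^\vee\oplus\Z)\otimes\Z_p$ is the permutation module. So the $p$-part is that of the cokernel of $\Hom(H,\CC^*)\to\Hom(H\cap\SG_4,\CC^*)$. This cokernel is $\Z/3$ for $H=\AG_5$ and zero otherwise. The two nonzero classes are opposite, so they give isomorphic $H$-varieties.

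The varieties in (i) and (ii) have lattice $\Lambda_1$, those in (iii) and (iv) have lattice $\Lambda_0$, and those in (v) have lattice $\Lambda_{d+1}$. In (ii) and (iv) the class is nonzero, because a $3$-cycle has no fixed point on the torus. So the list contains all the possibilities.
\end{proof}

We compare the hypersurfaces in (iii) and (iv) with the ambient spaces.

\begin{lemma}
\label{congruence}
Let $V$ be $V_1$ or $V_\chi$. Suppose that there is an $H$-stable family of irreducible curves in $V$ with exactly one member through a general point. Suppose also that $t$ has degree one on the image of a general member in $V/H$. Then $\{t=1\}/H\times\A^1\approx V/H$.
\end{lemma}

\begin{proof}
The images of the curves are the fibres of a map $V/H\dashrightarrow B$. Together with $t$ this map gives $V/H\approx B\times\A^1$. So $\{t=c\}/H\approx B$ for general $c$. All these hypersurfaces with $c\ne0$ are isomorphic by homotheties.
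\end{proof}

\begin{lemma}
\label{untwisted}
For $V=V_1$ and $H\ne\CG_5$ one has $\{t=1\}/H\times\A^1\approx V/H$.
\end{lemma}

\begin{proof}
For $\SG_5$ this is clear. For $\AG_5$ we use Mestre's pencils \cite{Me90}. Let $P=\prod(z-x_i)$, and let $r_i$ be nonzero numbers. The square of $\sum r_i/(z-x_i)$ has no residues if and only if $r$ lies in the kernel of the matrix $M$ of Lemma \ref{CM}. For general $x$ this kernel is a line, and by symmetry no coordinate vanishes on it.

So, up to a factor, there is a unique $Q$ of degree at most four such that $P'Q-PQ'$ is a square prime to $P$. The pencil $\langle P,Q\rangle$ is attached in the same way to its general member. All ramification indices of $Q/P$ are odd, so the monodromy lies in $\AG_5$, and the line $P+sQ$ in $V/\SG_5$ lifts to two lines in $V/\AG_5$. The function $t=-P(0)-sQ(0)$ has degree one on them, and Lemma \ref{congruence} applies.

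For $\DG_{10}$ and $\FG_{20}$ we use Poncelet pentagons. Take a curve $E$ of genus one, a function $z$ of degree two on it, a translation $\tau$ of order five and a point $u\in E$. These data depend on five parameters. Put $x_j=z(\tau^ju)$.

As $u$ varies, the pair $\{z(u),z(\tau u)\}$ describes a smooth conic in $\operatorname{Sym}^2\PP^1=\PP^2$. This conic passes through the five points $\{x_j,x_{j+1}\}$, so it is determined by $x$. Its preimage in $\PP^1\times\PP^1$ is $E$, with $z$ the first projection and $u=(x_0,x_1)$. The translation $\tau$ is the composition of the exchange of factors and the involution of $z$. Thus the data are recovered from $x$.

Hence exactly one of the curves $u\mapsto x$ passes through a general point of $V$. The group $\DG_{10}$ preserves each curve, and $j\mapsto2j$ replaces $\tau$ by $\tau^2$. The function $t=\prod z(\tau^ju)$ has degree ten on $E$, so it has degree one on $E/\DG_{10}$. Again Lemma \ref{congruence} applies.
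\end{proof}

We now construct a similar family in $V=V_\chi$. Let $\AG_4$ be the stabilizer of the index $0$, acting on $x_0$ by $\chi$. An equivariant map to $V$ is the same thing as its zeroth coordinate, which is a $\chi$-semi-invariant function. There is a nondegenerate invariant quadratic form $a=\sum_{i<j}c_{ij}x_ix_j$, and all $c_{ij}$ are nonzero. Let $e_k$ be the $k$-th elementary symmetric function of $c_{01}x_1,\ldots,c_{04}x_4$. The group $\AG_4$ permutes the terms $c_{0j}x_0x_j$ of $a$, so it acts on $e_k$ by $\chi^{-k}$. Therefore
$$
X_1=x_0,\qquad X_2=e_2,\qquad X_3=x_0(a-x_0e_1),\qquad X_4=x_0e_3
$$
are $\chi$-semi-invariants, and we also regard them as equivariant maps $V\to V$. The form $X_k$ has degree $k$, and it has degree at most one in each variable.

Let $C\to\PP^1$ be a connected Galois covering with group $\AG_5$ and with inertia groups of order $2$ or $5$. Suppose that $E=C/\AG_4$ has genus two. Denote by $\pi\colon E\to\PP^1$ the induced map of degree five, by $F$ a fibre of $\pi$, and by $p\mapsto\bar p$ the hyperelliptic involution.

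The covering $C/\VG_4\to E$ is unramified. So the $\chi$-semi-invariant functions form a line bundle $\LL$ of order three on $E$. Since $h^0(K_E\otimes\LL)=1$, one has $\LL\cong\OO(p-q)$ for a pair $(p,q)$, which is unique up to replacing it by $(\bar q,\bar p)$. A rational section $x_0$ of $\LL$ with divisor $p-q$ gives an equivariant map $x\colon C\dashrightarrow V$. The function $t$ on $\PP^1$ has divisor $\pi(p)-\pi(q)$.

\begin{definition}
\label{good}
The pair $(C,x)$ is \textit{good} if the following conditions hold:

(a) $\pi(p)$ and $\pi(q)$ are distinct and are not branch points;

(b) $q\ne\bar p$;

(c) $H^0(3K_E-F)=0$;

(d) $X_1,\ldots,X_4$ are linearly independent as functions on $C$.
\end{definition}

For a good pair $t$ is a coordinate on $\PP^1$, and $x$ is birational onto its image.

\begin{lemma}
\label{recover}
For a good pair $(C,x)$ and a general point $c\in C$, the curve $x(C)$ can be recovered from the point $x(c)\in V$.
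\end{lemma}

\begin{proof}
Take $F=\pi^*(\infty)$. Let $F_0=P_0+\ldots+P_4$ be the fibre over $t_0=t(c)$, numbered according to the coordinates. The function $y=x_0^3$ on $E$ takes the value $x_i(c)^3$ at $P_i$.

By (a) exactly one coordinate has a pole at each point of $C$ over $\infty$, and this pole is simple. So the $X_k$ lie in the four-dimensional space $H^0(\LL(F))$, and by (d) they span it. Evaluation at $c$ embeds this space in $V$, because $H^0(\LL(F-F_0))=H^0(\LL)=0$. Its image is the hyperplane spanned by the vectors $X_k(x(c))$, which depends only on $x(c)$.

Let $\eta'$ generate $H^0(K_E\otimes\LL^{-1})$. It is the zeroth coordinate of an equivariant holomorphic $1$-form on $C$ with values in $V^*$. For $f\in H^0(\LL(F))$ the trace of $f\eta'$ is a $1$-form on $\PP^1$ with at most one simple pole, so it is zero. Thus the value of $\eta'/dt$ at $c$, as a vector in $V^*$, is an equation of our hyperplane. The isomorphism $V^*\cong V$ given by $a$ turns $\eta'$ into a generator $\eta$ of $H^0(K_E\otimes\LL)$. Hence $x(c)$ determines all coordinates of $\eta/dt$ and $\eta'/dt$ at $c$, up to a common factor.

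The divisors of $\eta$ and $\eta'$ are $p+\bar q$ and $q+\bar p$. So $\omega=\eta/x_0$ and $\omega'=x_0\eta'$ are holomorphic $1$-forms on $E$ with divisors $q+\bar q$ and $p+\bar p$. By (b) their ratio $w=\omega'/\omega$ has degree two. The point $x(c)$ determines the values $w(P_i)$, and it determines the values $(\omega/dt)(P_i)$ up to a common factor.

The function $y$ has degree three. Hence $\CC(E)=\CC(w,y)$, and $1,w,w^2,w^3,y$ is a basis of $H^0(\OO(3q+3\bar q))$. The function $w^3/y$ has divisor $3\bar p-3\bar q$, so
$$
w^3/y=\kappa y+g(w),\qquad \kappa\in\CC^*,\quad \deg g\leqslant3.
$$
By (c) an element of $H^0(\OO(3q+3\bar q))$ is determined by its values on $F_0$. So we recover $\kappa$ and $g$. This gives the curve $E$, the functions $w$ and $y$, and the points $P_i$, $p$ and $q$.

The form $\omega$ is determined up to a factor by its divisor. Therefore we know the covectors $dt(P_i)$ up to a common factor, and with them the polar parts of $(t-t_0)^{-1}$. This determines $t$ up to a fractional linear transformation. The conditions $t(p)=0$, $t(q)=\infty$ and $t(P_0)=t_0$ remove the ambiguity. Finally, near $c$ the function $x_i(t)$ is the branch of $y^{1/3}$ at $P_i$ with the given initial value. So the germ of $x(C)$ is determined.
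\end{proof}

\begin{lemma}
\label{exist}
There is a good pair such that $C\to\PP^1$ has six branch points, all of index two.
\end{lemma}

\begin{proof}
We first find a good pair with three branch points of index five. Take Galois coverings of a line with groups $\AG_5$ and $\SG_3$, branched over the same three points with indices $(2,3,5)$ and $(2,3,2)$. Let $C$ be their normalized fibre product; it is the modular curve $X(10)$. The group $\AG_5\times\SG_3$ acts on $C$, and $C\to C/\AG_5=\PP^1$ has three branch points of index five. So $E$ has genus two. The group $\SG_3$ acts faithfully on $E$ and on $\PP^1$, and it preserves $\LL$ and the class of $F$. Let $\sigma,\tau\in\SG_3$ have orders three and two.

There are at most two choices of $(p,q)$, so $\sigma$ fixes $p$ and $q$. Thus $p,q,\bar p,\bar q$ lie over the two fixed points of $\sigma$ on $\PP^1$. These are not branch points, and $\tau$ exchanges them. Hence $\tau p\ne p$. Therefore $\tau p=\bar q$, and (b) follows.

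The element $\sigma$ acts by the same scalar on the tangent lines at $p$ and $\bar p$, and by different scalars at its two fixed points on $\PP^1$. So $\pi(p)=\pi(\bar p)$, and likewise $\pi(q)=\pi(\bar q)$. Since $\pi(\bar q)=\tau\pi(p)\ne\pi(p)$, we get (a).

If $3K_E-F$ were effective, it would be the class of a point fixed by $\SG_3$. This is impossible since stabilizers are cyclic. So (c) holds.

One has $\sigma^*x=\varepsilon x$ with $\varepsilon^3=1$. Moreover $\varepsilon\ne1$, because $\sigma^*t\ne t$. The function $X_k$ has eigenvalue $\varepsilon^k$. For (d) it is therefore enough to show that $X_2$ and $X_3$ are nonzero on $C$ and that $e_3$ is not constant on $C$.

If $X_3=0$ on $C$, then $x_i\partial_ia=a$ on $C$ for all $i$. Euler's formula gives $a=0$. Then all $\partial_ia$ vanish, which contradicts the nondegeneracy of $a$.

The squarefree cubic monomials span a sum of irreducible representations of dimensions $1$, $4$ and $5$. Nontrivial characters of $\AG_4$ occur only in the last summand. So $x_0X_2$ and $X_3$ generate the same submodule, and $X_2\ne0$ on $C$.

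Let $a'$ be the nondegenerate invariant quadratic form in the variables $1/x_i$, and put $b=ta'$. Up to a factor $e_3$ is the sum $b-x_0\partial_0b$ of those terms of the cubic form $b$ that do not contain $x_0$. Suppose that it is constant on $C$. Then by Euler's formula $b$ is constant and $x_i\partial_ib=\frac35b$ for all $i$. At a zero of $x_0$ all coordinates are finite, so $b=0$. Then all partial derivatives of $a'$ vanish on $C$, a contradiction. This proves (d).

Now we split each branch point into two. Over a small disc the map $\pi$ is $z\mapsto z^5$. We replace it by the Chebyshev polynomial $z^5-5sz^3+5s^2z$ with small $s$, and we do not change the covering outside the three discs. This polynomial has two critical values, each with ramification type $(2,2,1)$. Its monodromy group $\DG_{10}$ is contained in $\AG_5$. We get a family of smooth curves $E_s$ of genus two, with line bundles $\LL_s$, which come from $\AG_5$-coverings with six branch points for $s\ne0$.

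By (a) and (b) the difference map $E\times E\to\operatorname{Pic}^0(E)$ is \'etale at $(p,q)$. So $p$, $q$ and $x_0$ vary continuously with $s$. All four conditions of Definition \ref{good} are open, so they hold for small $s$.
\end{proof}

\begin{corollary}
\label{twisted}
For $V=V_\chi$ one has $\{t=1\}/\AG_5\times\A^1\approx V/\AG_5$.
\end{corollary}

\begin{proof}
The coverings with six branch points have three moduli, and $x$ can be multiplied by a constant. So Lemma \ref{exist} gives an irreducible four-dimensional algebraic family of invariant curves $x(C)$ whose general member is good. By Lemma \ref{recover} the map from the total space of this family to $V$ is generically injective. Both have dimension five, so the map is birational, and Lemma \ref{congruence} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{monomial}]
We go through the cases of Lemma \ref{lattices}. In case (v) the group $A_d\rtimes\FG_{20}$ contains and normalizes the Heisenberg group, and it contains $\iota$. So Proposition \ref{heisenberg} applies.

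In the other cases $\PP^4/\Gamma\times\PP^1$ is birational to $V_1/H$ or to $V_\chi/\AG_5$, by \eqref{cone}, Lemma \ref{untwisted} and Corollary \ref{twisted}. The variety $V_1/H$ is rational by Proposition \ref{reducible}.

The space $V_\chi$ consists of the traceless symmetric $3\times3$ matrices, with $\AG_5\subset\mathrm{SO}_3=\PGL_2$ acting by conjugation. Sending a matrix to the unordered triple of its eigenlines makes $V_\chi$ birational to an equivariant vector bundle of rank two over $\PGL_2/\SG_4$. By Lemma \ref{noname} one has
$$
V_\chi/\AG_5\approx\PP^3/(\AG_5\times\SG_4)\times\A^2.
$$
This variety is rational by Lemma \ref{other4}.
\end{proof}

\section{Primitive groups}

We first treat the primitive group of order $75$.

\begin{lemma}
\label{seventyfive}
For $\Gamma=\CG_5^2\rtimes\CG_3$ the variety $\PP^4/\Gamma\times\PP^2$ is rational.
\end{lemma}

\begin{proof}
The group $\Gamma$ is isomorphic to the subgroup of $\SL_3(\CC)$ generated by the diagonal matrices of order five and a cyclic permutation of coordinates. By Lemma \ref{noname} our variety is birational to $(\PP^4\times\PP^2)/\Gamma$. This is a Severi--Brauer variety over $\PP^2/\Gamma$ with a class $\alpha$ such that $5\alpha=0$.

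Let $T\subset\PP^2$ be the open torus. Compactify the torus $T/\CG_5^2$ by a del Pezzo surface of degree six. The group $\CG_3$ acts freely on the boundary hexagon and preserves the translation invariant $2$-form. So on the minimal resolution $S$ of the quotient the boundary $D$ is an anticanonical cycle of rational curves. The stabilizers of points of $T$ in $\Gamma$ are cyclic, and only finitely many points have a nontrivial one. By Remark \ref{brauer} the class $\alpha$ is unramified on $S\setminus D$.

After blowing up nodes of $D$ such a pair has a toric model \cite[Proposition 1.3]{GHK15}. In particular $S\setminus D$ contains an open subset $T'\cong(\CC^*)^2$. The $5$-torsion of the Brauer group of $T'$ is generated by the symbol of the two coordinates. So either $\alpha=0$, or $\alpha$ is the class of
$$
(\PP^4\times(\CC^*)^2)/\CG_5^2\to T',
$$
where the Heisenberg group is suitably identified with the $5$-torsion of $(\CC^*)^2$. By Lemma \ref{noname} the total space is birational to $\PP^4/\CG_5^2\times\PP^2$. It is rational by Proposition \ref{monomial}.
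\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{cone} one has $\CC^5/G\approx\PP^4/\Gamma\times\PP^1$, so the answer depends only on $\Gamma$. By Propositions \ref{reducible} and \ref{monomial} we may assume that $\Gamma$ is one of the groups of Theorem \ref{class5} other than $\PSL_2(\F_{11})$.

The groups $\SG_6$ and $\PSp_4(\F_3)$ are images of reflection groups. The quotient of a five-dimensional irreducible representation of $\SG_5$ is rational by \cite{SB89}.

For $\AG_6$ the proof of \cite[Theorem 1]{STZ26} gives free generators of $\CC(x_1,\ldots,x_6)^{\AG_6}$. Three of them are homogeneous of degree zero and three are homogeneous of degree one. So $\PP^5/\AG_6$ is rational. Its open subset $\sum x_i\ne0$ is the quotient of the five-dimensional representation.

Let $\Gamma=\CG_5^2\rtimes K$. If $|K|$ is even, then $K$ contains the only involution $\iota$ of $\SL_2(\F_5)$, and we use Proposition \ref{heisenberg}. An irreducible subgroup $K$ of odd order is $\CG_3$, and this case is Lemma \ref{seventyfive}.
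\end{proof}

\begin{proof}[Proof of Corollary \ref{noether}]
For abelian groups the quotient is toric, so we may assume that $|G|\geqslant6$. Adding trivial summands, we get a faithful representation $V$ of dimension five. The sum of its distinct irreducible summands is faithful, and it is a direct summand both of $V$ and of the regular representation $R$. By Lemma \ref{noname} one has $R/G\approx V/G\times\A^{|G|-5}$. This variety is rational by Theorem \ref{main}.
\end{proof}

\end{document}
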